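\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Haus}{\mathcal{H}^2}
\newcommand{\Will}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}_\delta}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\vol}{vol}

\title[Canham-Helfrich flow in a Stokes fluid]{Global regularity for the Canham-Helfrich flow\\ of inextensible vesicles in a Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

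\begin{abstract}
We study the relaxation of a locally inextensible Canham-Helfrich membrane in a three-dimensional Stokes fluid. For membranes of spherical type with initial energy below an explicit threshold, we prove that the solution is unique, stays smooth and embedded for all times, and converges to an equilibrium. Without spontaneous curvature, the threshold is Willmore energy $8\pi$. The reduced volume and the two viscosities are arbitrary, and the initial shape need not be close to an equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

The bending of a closed lipid membrane $M\subset\RR^3$ is measured by the {\it Canham-Helfrich energy}
\begin{equation}\label{eq:E}
E(M)=\int_M\Big(\frac\beta2(H-H_0)^2+\gamma K\Big)\,{\rm d}\Haus ,
\end{equation}
see \cite{Can,Hel}. Here $H$ and $K$ are the mean and the Gauss curvature, $\beta>0$ and $\gamma\in\RR$ are rigidities, and $H_0\in\RR$ is the spontaneous curvature.

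A vesicle is filled with a viscous liquid and suspended in another one, and its membrane cannot be stretched. At the size of a cell, inertia is negligible. The standard model for its motion \cite{KWSL,VRBZ} is therefore the free boundary problem
\begin{equation}\label{eq:system}
\begin{aligned}
\dv S=0,\qquad \dv u&=0&&\text{in }\RR^3\setminus M(t),\\
[u]=0,\qquad \dv_Mu&=0&&\text{on }M(t),\\
[S]\nu&=(G-\sigma H)\nu-\nabla\sigma&&\text{on }M(t),
\end{aligned}
\end{equation}
where $M(t)$ moves with the fluid velocity $u$, which vanishes at infinity. In \eqref{eq:system}, $S=2\mu e(u)-pI$ is the stress, $[\,\cdot\,]$ is the jump across the membrane, and $G$ is the $L^2$ gradient of $E$. The {\it tension} $\sigma$ is an unknown function, namely, the multiplier of the inextensibility constraint. System \eqref{eq:system} is the gradient flow of $E$ with respect to viscous dissipation. We ask whether a vesicle which starts far from equilibrium remains smooth and comes to rest.

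We first recall what is known. In the stationary case, {\sc Schygulla} \cite{Sch} proved that for $H_0=0$ a smooth embedded minimizer of spherical type exists for every isoperimetric ratio, and that its Willmore energy is less than $8\pi$. Spontaneous curvature is treated by {\sc Mondino \& Scharrer} \cite{MS} in the parametric setting and by {\sc Brazda, Lussardi, \& Stefanelli} \cite{BLS} for varifolds.

For evolutions without a fluid, the model result is due to {\sc Kuwert \& Sch\"atzle} \cite{KS}: the $L^2$ Willmore flow of a sphere with energy at most $8\pi$ is global and converges. Singular examples above $8\pi$ were found by {\sc Blatt} \cite{Bla}, see also {\sc M\"ader-Baumdicker \& Seidel} \cite{MBS}. {\sc Rupp, Scharrer, \& Schlierf} \cite{RSS} obtained convergence below an energy threshold for the $L^2$ flow of \eqref{eq:E} with fixed total area and volume. The starting point of the present work is the paper by {\sc Brazda, Kru\v z\'ik, \& Stefanelli} \cite{BKS}. They represent the viscous environment by a Wasserstein distance and construct global Generalized Minimizing Movements of varifolds. Regularity, uniqueness, and convergence to equilibrium are left open there.

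For hydrodynamic membrane models, local well-posedness was proved by {\sc Cheng, Coutand, \& Shkoller} \cite{CCS}, {\sc Wang, Zhang, \& Zhang} \cite{WZZ}, and {\sc K\"ohne \& Lengeler} \cite{KL}. The planar version of \eqref{eq:system} is studied by {\sc Garc\'ia-Ju\'arez, Kuo, \& Mori} \cite{GKM}. The closest earlier result is by {\sc Lengeler} \cite{Len}, who proved global existence and convergence for data near a local minimizer. The model of \cite{KL,Len} differs from \eqref{eq:system} by a membrane viscosity and a bounded container. To our knowledge, global smooth solutions far from equilibrium have not been obtained for any of the three-dimensional models.

Our main result (Theorem \ref{thm:main}) provides such solutions for \eqref{eq:system}. If $M^0$ is a smooth embedded surface of spherical type with area $m_0$ and
\begin{equation}\label{eq:threshold}
\|H-H_0\|_{L^2(M^0)}+|H_0|\sqrt{m_0}\le\sqrt{32\pi},
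\end{equation}
then there is a unique smooth solution, it is global and embedded, and it converges smoothly to an equilibrium. For $H_0=0$, condition \eqref{eq:threshold} says that the Willmore energy is at most $8\pi$. By \cite{Sch}, such data exist for every reduced volume. The core of the proof is the inequality
\begin{equation}\label{eq:key}
\frac{\rm d}{{\rm d}t}D^2\le C(1+D^2)D^2,\qquad D^2:=\int_{\RR^3}2\mu|e(u)|^2=-\frac{\rm d}{{\rm d}t}E,
\end{equation}
which bounds $\log(1+D^2)$ in terms of its initial value and the energy.

Differentiating the dissipation is a classical device, see {\sc Struwe} \cite{Str} and, for interfaces, \cite{AFJM,COW}. Here the difficulty is that pressure and tension are nonlocal and scale like the bending force, so that $C$ has to be independent of any pointwise curvature bound. We resolve this in three steps. First, below $8\pi$ the membrane is a uniformly bi-Lipschitz sphere, and this is enough to bound the tension in $L^4$ and the bending force in $W^{-1,4}$ by $1+D$. Second, the force controls the curvature, by a blow-up argument modeled on \cite{KS}. Third, the normal component of the vorticity solves an equation which contains neither pressure nor tension. This controls the tangential flow, on which bending has no smoothing effect.

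Section \ref{sec:2} collects notation and the results that we quote. Section \ref{sec:3} contains estimates on the Canham-Helfrich functional, in particular the curvature bound (Proposition \ref{prop:curv}). In Section \ref{sec:4} we introduce the flow, prove local existence in any genus (Proposition \ref{prop:local}), and bound pressure and tension (Proposition \ref{prop:tension}). Inequality \eqref{eq:key} and the main result are proved in Section \ref{sec:5}, which ends with an extension to initial surfaces of finite energy (Corollary \ref{cor:rough}).

\section{Notation and preliminaries}\label{sec:2}

\subsection{Surfaces and velocity fields}

Unless stated otherwise, a {\it surface} $M\subset\RR^3$ is smooth, closed, connected, and embedded. It is of {\it spherical type} if it is diffeomorphic to $\Sp$. We write $\Omega^-$ for the enclosed domain, $\Omega^+$ for the exterior one, and $\vol(M)=|\Omega^-|$. Jumps are outer minus inner values. The outer normal is $\nu$, the second fundamental form is $B=-\nabla\nu$, its trace-free part is $B^\circ$, and $H=\tr B$. Thus the unit sphere has $H=-2$, as in \cite{BKS}. Area and volume elements are omitted from integrals. Maps $\eta\colon M\to\RR^3$ are differentiated componentwise, and
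$$\int_M\dv_M\eta=-\int_MH\,\eta\cdot\nu .$$
The dual of $W^{1,4/3}(M)$ is denoted by $W^{-1,4}(M)$.

Velocity fields belong to $\cU:=\{u\in L^6(\RR^3;\RR^3):\nabla u\in L^2\}$, with norm $\|\nabla u\|_{L^2}$. We put $e(u):=\sym\nabla u$. The viscosity $\mu$ takes constant values $\mu^\pm>0$ in $\Omega^\pm$. By Korn's inequality in $\RR^3$, the form
$$a(u,\varphi):=\int_{\RR^3}2\mu\, e(u):e(\varphi)$$
is bounded and coercive on $\cU$, with constants depending on $\mu^\pm$ only.

\subsection{Willmore energy}

Let $\Will(M):=\frac14\int_MH^2$. For surfaces of spherical type, the Gauss-Bonnet theorem gives
\begin{equation}\label{eq:GB}
\int_M|B|^2=4\Will(M)-8\pi,\qquad \int_M|B^\circ|^2=2\Will(M)-8\pi .
\end{equation}
Letting the outer radius tend to infinity in Simon's monotonicity identity \cite{Sim}, one gets
\begin{equation}\label{eq:mono}
\frac{\Haus(M\cap B_s(x_0))}{s^2}+\frac1{2s^2}\int_{M\cap B_s(x_0)}H\,\nu\cdot(x-x_0)\le\frac{\Will(M)}4
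\end{equation}
for every ball $B_s(x_0)$. In particular, $\Haus(M\cap B_s(x_0))\le C\,\Will(M)s^2$. Immersions with $\Will<8\pi$ are embeddings \cite{LY}.

\begin{theorem}[Conformal parametrization, \cite{LS}]\label{thm:LS}
Let $M$ be of spherical type with area $m_0$ and $\Will(M)\le8\pi-\delta$. After a translation, $M$ has a conformal parametrization $f\colon\Sp\to M$, with induced metric $e^{2w}g_{\Sp}$, such that $\|f\|_{W^{2,2}}+\|w\|_{L^\infty}\le C(\delta,m_0)$.
\end{theorem}

A {\it Willmore surface} is a solution of $\Delta H+|B^\circ|^2H=0$.

\begin{theorem}[Removability, {\cite[Sec.~4]{KS}}]\label{thm:KS}
Let $N\subset\RR^3$ be a smooth, properly embedded, noncompact Willmore surface with $\int_N|B|^2<\infty$ and $\liminf_{s\to\infty}s^{-2}\Haus(N\cap B_s(0))<2\pi$. Then the closure of the image of $N$ under an inversion with center outside $N$ is a smooth closed Willmore surface.
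\end{theorem}

We also use that a Willmore surface of spherical type with $\Will<8\pi$ is round \cite{Bry}.

\subsection{Bi-Lipschitz spheres}

The next lemma combines known results. Its point is that the constants do not depend on the curvature.

\begin{lemma}[Extension and pressure]\label{lem:ext}
Let the surface $M$ be the image of $\Sp$ under an $L$-bi-Lipschitz map. The following holds with $C=C(L)$.
\begin{enumerate}
\item[(i)] $\|u\|_{L^2(M)}\le C\|\nabla u\|_{L^2}$ for $u\in\cU$. Every $\eta\in W^{1,4/3}(M;\RR^3)$ is the trace of some $\varphi\in\cU$ with $\|\nabla\varphi\|_{L^2}\le C\|\eta\|_{W^{1,4/3}(M)}$.
\item[(ii)] If $p\in L^2(\RR^3)$ has mean value $\bar p$ on $\Omega^-$, then
$$\|p-\bar p\,1_{\Omega^-}\|_{L^2}\le C\sup\Big\{\int_{\RR^3}p\dv\varphi:\ \varphi\in\cU,\ \varphi|_M=0,\ \|\nabla\varphi\|_{L^2}\le1\Big\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The set $M$ is Ahlfors $2$-regular. By \cite[Ch.~V--VII]{JW}, the trace space of $H^1(\RR^3)$ on $M$ is $H^{1/2}(M)$ with the Gagliardo norm, and the trace and extension operators are bounded in terms of $L$. Together with $W^{1,4/3}(\Sp)\subset H^{1/2}(\Sp)$ and $\cU\subset L^6$, this gives (i).

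After a translation, $M\subset B_R(0)$ with $R=R(L)$. The complementary components of a bi-Lipschitz sphere are uniform domains with constants depending on $L$ only \cite{Vai,Mac}. Hence $\Omega^-$ and $\Omega^+\cap B_{2R}(0)$ are John domains with such constants. On a John domain, $\dv$ has a right inverse from $L^2$ functions of mean zero to $H^1_0$, bounded in terms of the John constants \cite{ADM}. By duality, this bounds the difference between $p$ and its mean on each of the two domains. Outside $B_R(0)$ the divergence equation is solvable without a mean value condition \cite[Sec.~III.3]{Gal}, which bounds $\|p\|_{L^2(\RR^3\setminus B_R(0))}$. Comparing on $B_{2R}(0)\setminus B_R(0)$ bounds the outer mean, and (ii) follows.
\end{proof}

\section{Canham-Helfrich functional}\label{sec:3}

No fluid is involved in this section. Since the topology never changes, the Gauss term in \eqref{eq:E} is constant, and we set $\gamma=0$ from now on.

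\subsection{First and second variation}

The first variation is $\delta E(\eta)=\int_MG\,\eta\cdot\nu$, where
\begin{equation}\label{eq:G}
G=\beta\Big(\Delta H+|B|^2(H-H_0)-\tfrac12H(H-H_0)^2\Big).
\end{equation}
Given a smooth $v\colon M\to\RR^3$, let $f_\varepsilon:={\rm id}+\varepsilon v$ and let $J_\varepsilon$ be its Jacobian. We denote by $q$ the tangent field with components $q_i:=\nu\cdot\partial_iv$ and by $\nabla q$ its covariant derivative. For a function $\sigma$ on $M$ we set
$$Q_\sigma(v):=\frac{{\rm d}^2}{{\rm d}\varepsilon^2}\Big|_{\varepsilon=0}\Big(E(f_\varepsilon(M))+\int_M\sigma J_\varepsilon\Big).$$

\begin{lemma}[Variations]\label{lem:var}
There are $c,C>0$, depending on $\beta$ and $H_0$ only, such that
\begin{align}
|\delta E(v)|&\le C\int_M\Big((1+|B|)|\Delta v|+(1+|B|^2)|\nabla v|\Big),\label{eq:var1}\\
Q_\sigma(v)&\ge c\int_M|\nabla q|^2-C\int_M\big(1+|B|^2+|\nabla H|+|\sigma|\big)|\nabla v|^2.\label{eq:var2}
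\end{align}
\end{lemma}

\begin{proof}
Primes denote derivatives at $\varepsilon=0$. The first derivatives of the metric $g_\varepsilon$, the normal $\nu_\varepsilon$, and $J_\varepsilon$ are $O(|\nabla v|)$, their second derivatives are $O(|\nabla v|^2)$, and $\nu'=-q$. With the Hessian $\nabla_{ij}$ of $M$ we have
$$H_\varepsilon=g_\varepsilon^{ij}\,\nu_\varepsilon\cdot(B_{ij}\nu+\varepsilon\nabla_{ij}v),\qquad \nu\cdot\nabla_{ij}v=\nabla_iq_j+O(|B||\nabla v|).$$
Hence $H'=\nu\cdot\Delta v+O(|B||\nabla v|)$, which gives \eqref{eq:var1}. Moreover,
$$H'=\dv q+O(|B||\nabla v|),\qquad H''=-2q\cdot\Delta v+O\big(|\nabla q||\nabla v|+|B||\nabla v|^2\big).$$
We insert these in
$$Q_\sigma(v)=\beta\int_M\Big((H')^2+(H-H_0)(H''+2H'J')+\tfrac12(H-H_0)^2J''\Big)+\int_M\sigma J''$$
and integrate the term $(H-H_0)\,q\cdot\Delta v$ by parts. Writing $I$ for the last integral in \eqref{eq:var2}, we get
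$$Q_\sigma(v)\ge\frac\beta2\int_M(\dv q)^2-C\int_M(1+|B|)|\nabla q||\nabla v|-CI .$$
Since $\nabla_{ij}v$ is symmetric, $\curl q=O(|B||\nabla v|)$. Bochner's formula gives
$$\int_M|\nabla q|^2=\int_M\big((\dv q)^2+(\curl q)^2-K|q|^2\big)\le\int_M(\dv q)^2+CI,$$
and \eqref{eq:var2} follows from Young's inequality.
\end{proof}

\subsection{Uniform embeddedness}

Fix $m_0>0$ and $\delta\in(0,1)$, and consider the class
$$\cS:=\big\{M\text{ of spherical type}:\ \Haus(M)=m_0,\ \Will(M)\le8\pi-\delta,\ 36\pi\vol(M)^2\le(1-\delta)m_0^3\big\}.$$
In statements about $\cS$, constants depend only on $\delta$, $m_0$, $\beta$, $H_0$, and $\mu^\pm$.

\begin{lemma}[Bi-Lipschitz bound]\label{lem:bilip}
For $M\in\cS$, the map $f$ of Theorem \ref{thm:LS} satisfies
$$C^{-1}|y-y'|\le|f(y)-f(y')|\le C|y-y'|\qquad\forall\, y,y'\in\Sp .$$
\end{lemma}

\begin{proof}
The upper bound follows from the bound on $w$. If the lower one fails, there are $M_j\in\cS$ and points with $\rho_j:=|y_j-y_j'|>0$ and $|f_j(y_j)-f_j(y_j')|/\rho_j\to0$. Along a subsequence, the area measures of $(M_j-f_j(y_j))/\rho_j$ converge to a measure $\mathfrak m$, and the mean curvature vectors converge weakly to a field in $L^2(\mathfrak m)$. Inequality \eqref{eq:mono} passes to the limit for almost every $s$. By H\"older's inequality, its second term then vanishes as $s\to0$. Thus
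\begin{equation}\label{eq:dens}
\liminf_{s\to0}s^{-2}\mathfrak m(B_s(0))\le2\pi-\delta/4 .
\end{equation}

Now restrict $f_j$ to the disjoint discs of radius $\rho_j/3$ around $y_j$ and $y'_j$, and rescale source and target by $1/\rho_j$. In conformal charts, these maps are bounded in $W^{2,2}\cap W^{1,\infty}$. A subsequence converges, uniformly and in $W^{1,2}$, to two conformal $W^{2,2}$ immersions whose conformal factors are bounded above and below. Both send the center of the disc to $0$, and the sum of their area measures is at most $\mathfrak m$. The conformal factor of such an immersion is continuous \cite{MSv}. If $\ell$ is its value at the center, the disc of radius $r$ is therefore mapped into a ball of radius $(1+o(1))\ell r$ around $0$ and has area $(1+o(1))\pi\ell^2r^2$. So each disc contributes at least $\pi$ to the left-hand side of \eqref{eq:dens}, a contradiction.
\end{proof}

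In particular, Lemma \ref{lem:ext} and the embedding $W^{1,4/3}(M)\subset L^4(M)$ hold uniformly on $\cS$. Moreover, intrinsic and Euclidean distances on $M$ are comparable. It follows that, for $x\in M$ and $\rho\|B\|_{L^\infty}$ small, $M\cap B_\rho(x)$ is a single graph of slope at most $C\rho\|B\|_{L^\infty}$.

\subsection{Curvature bound in terms of the force}

The three norms in the next estimate have the same scaling.

\begin{prop}[Curvature bound]\label{prop:curv}
Every $M\in\cS$ satisfies
$$\|B\|_{L^\infty}^{3/2}+\|\nabla H\|_{L^4}\le C\big(1+\|G\|_{W^{-1,4}}\big).$$
\end{prop}

\begin{proof}
Set $b:=\|B\|_{L^\infty}$. By \eqref{eq:GB}, $\||B|^3\|_{L^{4/3}}\le b^{3/2}\|B\|_{L^2}^{3/2}\le Cb^{3/2}$. Since $L^{4/3}\subset W^{-1,4}$, formula \eqref{eq:G} bounds $\Delta H$ in $W^{-1,4}$. The weak form of the Laplacian is conformally invariant, so Theorem \ref{thm:LS} and the Calder\'on-Zygmund estimate on $\Sp$ give
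\begin{equation}\label{eq:gradH}
\|\nabla H\|_{L^4}\le C\big(1+\|G\|_{W^{-1,4}}+b^{3/2}\big).
\end{equation}

It remains to bound $b$. Suppose that $M_j\in\cS$ and $b_j^{-3/2}(1+\|G_j\|_{W^{-1,4}})\to0$. Let $N_j:=b_j(M_j-x_j)$, where $x_j$ is a maximum point of $|B|$. On $N_j$ we have $|B|\le1=|B|(0)$, and $\|\nabla H\|_{L^4}\le C$ by \eqref{eq:gradH}. In balls of a fixed radius, $N_j$ is a single graph. The mean curvature equation bounds these graphs in $W^{3,4}\subset C^{2,1/2}$. Hence a subsequence converges locally in $C^2$ to a properly embedded surface $N$ with $|B|(0)=1$. It is connected by Lemma \ref{lem:bilip}, and it is noncompact because the $N_j$ are connected and their areas diverge.

If $\phi\in C_c^\infty(\RR^3)$, the function $\phi(b_j(\cdot-x_j))$ has norm $O(b_j^{-1/2})$ in $W^{1,4/3}(M_j)$. Thus the expression \eqref{eq:G} for $N_j$, with $H_0/b_j$ in place of $H_0$, has integral against $\phi$ of order $b_j^{-3/2}\|G_j\|_{W^{-1,4}}\to0$. So $N$ is a weak solution of $\Delta H+|B^\circ|^2H=0$, and it is smooth by Schauder theory. From \eqref{eq:GB} we have
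$$\int_N|B|^2<\infty,\qquad\int_N|B^\circ|^2\le8\pi-2\delta .$$
Inequality \eqref{eq:mono} holds for $N$ with right-hand side $2\pi-\delta/4$. For each fixed $R$, its second term is at most $C_R/s+C\|H\|_{L^2(N\setminus B_R(0))}$ in modulus, and hence vanishes as $s\to\infty$.

Theorem \ref{thm:KS} now turns $N$ into a closed Willmore surface $\bar N$. Its genus is zero, since each compact part of $N$ embeds in some $N_j$. By conformal invariance, $\int_{\bar N}|B^\circ|^2<8\pi$, that is, $\Will(\bar N)<8\pi$. Hence $\bar N$ is round and $N$ is a plane, which contradicts $|B|(0)=1$.
\end{proof}

\section{Stokes setting}\label{sec:4}

We now couple the membrane to the fluid. The flow is defined in Subsection \ref{ssec:weak} and constructed for short times in Subsection \ref{ssec:local}. Subsection \ref{ssec:tension} contains the estimates at a fixed time.

\subsection{Weak formulation}\label{ssec:weak}

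For a given surface $M$, system \eqref{eq:system} asks for $(u,p,\sigma)\in\cU\times L^2(\RR^3)\times H^{1/2}(M)$ with $\dv u=0$, $\dv_Mu=0$, and
\begin{equation}\label{eq:weak}
a(u,\varphi)-\int_{\RR^3}p\dv\varphi+\int_M\sigma\dv_M\varphi+\delta E(\varphi)=0\qquad\forall\,\varphi\in\cU .
\end{equation}
We call a field in $\cU$ {\it admissible} if it satisfies both constraints.

\begin{lemma}[Solvability]\label{lem:solv}
Let $M$ be of class $W^{3,4}$, with nonconstant mean curvature. Then the problem above is uniquely solvable with any element of $\cU^*$ in place of $\delta E$. The normal traces of admissible fields are exactly the $V\in H^{1/2}(M)$ with $\int_MV=\int_MHV=0$.
\end{lemma}

\begin{proof}
Let $(k,g)\in L^2(\RR^3)\times H^{-1/2}(M)$. Take any $V\in H^{1/2}(M)$ with $\int_MV=\int_{\Omega^-}k$ and $\int_MHV=-\langle g,1\rangle$. Such $V$ exist because $H$ is not constant. Solve $\Delta z=g+HV$ in $H^{3/2}(M)$ and extend $\nabla z+V\nu$ to $\varphi\in\cU$. Then $\dv_M\varphi=g$. Adding fields which vanish on $M$, we achieve $\dv\varphi=k$ in $\Omega^\pm$ \cite[Sec.~III.3]{Gal}. Thus the constraint operator is onto, and the first claim is Brezzi's theorem \cite{Bre}. The second one follows from the case $(k,g)=0$ and the divergence theorem.
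\end{proof}

By Alexandrov's theorem, the lemma applies unless $M$ is a round sphere. We write $D=D(M):=a(u,u)^{1/2}$ and call $M$ an {\it equilibrium} if $G=\bar\sigma H+\bar p$ for two constants $\bar\sigma$ and $\bar p$. This is equivalent to $u=0$.

\begin{definition}[Smooth solutions]
A smooth family of surfaces $M(t)$ is a {\em smooth solution} if its normal velocity is $u\cdot\nu$, where $u$ is admissible and solves \eqref{eq:weak} for $M(t)$.
\end{definition}

Smooth solutions preserve area and volume, and $\varphi=u$ in \eqref{eq:weak} gives
\begin{equation}\label{eq:energy}
\frac{\rm d}{{\rm d}t}E(M(t))=-D^2 .
\end{equation}
A solution which starts from a round sphere stays round by the isoperimetric inequality, and is then constant by \eqref{eq:energy}. No other solution is ever round.

\subsection{Local existence}\label{ssec:local}

We need a local theory in a space in which $W^{3,4}$ bounds give compactness. Let $M_*$ be as in Lemma \ref{lem:solv}. Choose a smooth surface $\Sigma$, with normal $n$, which is close to $M_*$ in $C^2$. Then $M_*=M_{h_*}$ for a small $h_*\in W^{3,4}(\Sigma)$, where
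$$M_h:=\{y+h(y)n(y):y\in\Sigma\}.$$
On $\Sigma$ we use the spaces
$$\mathbb E:=W^{1,5}(0,T;H^{1/2})\cap L^5(0,T;H^{7/2}),\qquad X:=B^{29/10}_{2,5}.$$
Here $X$ is the trace space of $\mathbb E$. We have $H^3\subset X\subset H^{11/4}$, and the first embedding is compact.

\begin{prop}[Local solutions]\label{prop:local}
There are $T>0$ and a neighborhood $\mathcal N$ of $h_*$ in $X$ such that each $h^0\in\mathcal N$ is the initial value of a unique solution $M_{h(t)}$ with $h\in\mathbb E$. The map $h^0\mapsto h$ is continuous from $\mathcal N$ to $C^\infty((0,T)\times\Sigma)$. If $h^0$ is smooth, then $h$ is smooth up to $t=0$. For $t>0$ the tension is smooth, $u$ and $p$ are smooth up to the membrane from both sides, and all space-time derivatives of $\nabla u$ and $p$ belong to $L^2(\Omega^\pm)$, locally uniformly in time.
\end{prop}

\begin{proof}
{\it Step 1: A quasilinear equation.} We pull back \eqref{eq:weak} by the map which sends $y+rn(y)$ to $y+(r+\chi(r)h(y))n(y)$, with a fixed cut-off $\chi$, and is the identity away from $\Sigma$. The bulk coefficients depend smoothly on $h\in H^{11/4}\subset C^1$, with values in $L^\infty$. The surface coefficients are smooth functions of $(y,h,\nabla h)$. They belong to the algebra $H^{7/4}$, which acts on $H^s$ for $|s|\le7/4$. By Lemma \ref{lem:solv}, the solution operator exists and depends smoothly on $h$ near $h_*$ in $H^{11/4}$.

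A field $\varphi$ changes the height at the rate $R_h\varphi:=(\varphi\cdot\nu)/(n\cdot\nu)$. For $g\in H^{-1/2}$, let $u$ be the solution with $\langle g,R_h\,\cdot\,\rangle$ in place of $\delta E$, and set $\cK(h)g:=-R_hu\in H^{1/2}$. Writing $E(h)$ for $E(M_h)$, the flow reads $\partial_th=-\cK(h)E'(h)$.

We have $E(h)=\frac12\int_\Sigma(L_hh+c)^2$, where $L_h=a^{ij}\nabla_{ij}$ is elliptic and $a^{ij}$, $c$ are smooth functions of $(y,h,\nabla h)$. Hence
$$E'(h)=L_h^*L_hh+Z(h),\qquad Z(h)=L_h^*c+\dv Z_1+Z_0,$$
where $Z_0$ and $Z_1$ are polynomials of degree at most two in $\nabla^2h$, with coefficients of the same type. As $H^{3/4}\cdot H^{3/4}\subset H^{1/2}$, the map $Z$ is smooth from $H^{11/4}$ to $H^{-1/2}$. We arrive at
\begin{equation}\label{eq:quasi}
\partial_th+A(h)h=-\cK(h)Z(h),\qquad A(h):=\cK(h)L_h^*L_h\colon H^{7/2}\to H^{1/2},
\end{equation}
with smooth dependence on $h\in X$.

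{\it Step 2: Maximal regularity.} Let $h=h_*$. The operator $\cK$ is symmetric, and $\langle g,\cK g\rangle$ is the supremum of $\langle g,R\varphi\rangle^2/a(\varphi,\varphi)$ over admissible $\varphi\ne0$. By Lemma \ref{lem:solv}, the functions $R\varphi$ fill a closed subspace of codimension two in $H^{1/2}$. Let $z_1,z_2$ span a complement and put $\Pi g:=\sum_i\langle g,z_i\rangle z_i$. Then $\cK+\Pi\colon H^{-1/2}\to H^{1/2}$ is symmetric and coercive.

The operator $P:=L^*L+1$ is symmetric and positive. Since $a^{ij}\in W^{2,4}$, second order elliptic regularity for $L^*$ and $L$ shows that it maps $H^{7/2}$ isomorphically onto $H^{-1/2}$. Therefore $(\cK+\Pi)P$, with domain $H^{7/2}$, is positive and self-adjoint in $H^{1/2}$ for the scalar product $\langle(\cK+\Pi)^{-1}\cdot,\cdot\rangle$. It differs from $A(h_*)$ by a compact operator $H^{7/2}\to H^{1/2}$. Thus $-A(h_*)$ generates an analytic semigroup on a Hilbert space, and $A(h_*)$ has maximal $L^5$ regularity on bounded intervals. Existence, uniqueness, and continuous dependence in $\mathbb E$ now follow from \cite[Thm.~5.1.1]{PS}.

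{\it Step 3: Smoothness.} We use the parameter trick of \cite{Ang}, see also \cite{PS}. Let $Y_1,Y_2,Y_3$ be smooth vector fields spanning each tangent plane of $\Sigma$, and let $\theta_s$ be the time-one flow of $\sum_is_iY_i$. It extends to a smooth family of diffeomorphisms of $\RR^3$ which equal the identity outside a compact set.

For small $(\alpha,s)$, the function $h((1+\alpha)t)\circ\theta_{ts}$ solves the equation obtained from \eqref{eq:quasi} by composing the reference parametrization with $\theta_{ts}$, inserting a factor $1+\alpha$, and adding a first order transport term. By the construction of Step 1, this equation depends smoothly on $(\alpha,s)$. For $T$ and $\mathcal N$ small, its linearization at $h$ has maximal regularity. By the implicit function theorem, its solution in $\mathbb E\subset C([0,T];X)$ depends smoothly on $(h^0,\alpha,s)$. This gives smoothness for $t>0$ and the asserted continuity. For smooth $h^0$ we use $\theta_s$ instead of $\theta_{ts}$ and recover time derivatives from the equation.

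The same argument for \eqref{eq:weak} shows that the pull-back of $(u,p,\sigma)$ has time derivatives and tangential derivatives of all orders in $\cU\times L^2\times H^{1/2}$. So $\sigma$ and $u|_M$ are smooth. The remaining claims follow from the regularity theory of the Dirichlet problem for the Stokes system in $\Omega^\pm$ \cite[Ch.~IV--V]{Gal}.
\end{proof}

Consequently, every surface $M^0$ is the initial value of a unique smooth solution on a maximal interval $[0,T_*)$.

\subsection{Tension and pressure bounds}\label{ssec:tension}

On $\cS$, the dissipation controls all other quantities.

\begin{prop}[Bounds by the dissipation]\label{prop:tension}
Let $M\in\cS$, and let $\bar\sigma$ and $\bar p$ be the mean values of $\sigma$ on $M$ and of $p$ on $\Omega^-$. Then
\begin{align}
\|G-\bar\sigma H-\bar p\|_{W^{-1,4}(M)}&\le CD,\label{eq:slope}\\
\|p\|_{L^2(\RR^3)}+\|\sigma\|_{L^4(M)}+\|B\|_{L^\infty(M)}^{3/2}+\|\nabla H\|_{L^4(M)}&\le C(1+D).\label{eq:all}
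\end{align}
\end{prop}

\begin{proof}
{\it Step 1: Oscillations.} Testing \eqref{eq:weak} with fields which vanish on $M$, we get $\|p-\bar p\,1_{\Omega^-}\|_{L^2}\le CD$ from Lemma \ref{lem:ext} (ii). Testing next with the extensions of Lemma \ref{lem:ext} (i), we obtain for all smooth $\eta\colon M\to\RR^3$ that
\begin{equation}\label{eq:force}
\Big|\delta E(\eta)+\int_M\sigma\dv_M\eta-\bar p\int_M\eta\cdot\nu\Big|\le CD\,\|\eta\|_{W^{1,4/3}} .
\end{equation}

Let $g$ be smooth with mean zero on $M$, solve $\Delta z=g$, and take $\eta=\nabla z$. We identify $M$ with $\Sp$ by the map $f$ of Theorem \ref{thm:LS}. Then $\Delta_{\Sp}z=e^{2w}g$ and $\eta=e^{-2w}{\rm d}f(\nabla_{\Sp}z)$, where $2e^{2w}=|\nabla f|^2$. With derivatives taken on $\Sp$, it follows that
$$\|\eta\|_{W^{1,4/3}}\le C\|\nabla^2z\|_{L^{4/3}}+C\|f\|_{W^{2,2}}\|\nabla z\|_{L^4}\le C\|g\|_{L^{4/3}} .$$
As $\eta$ is tangential, \eqref{eq:force} reduces to $|\int_M\sigma g|\le CD\|g\|_{L^{4/3}}$. Hence $\|\sigma-\bar\sigma\|_{L^4}\le CD$, and \eqref{eq:force} remains true with $\bar\sigma$ in place of $\sigma$. Finally, take $\eta=\phi\nu$. Since
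\begin{equation}\label{eq:phinu}
\|\phi\nu\|_{W^{1,4/3}}\le C\big(\|\phi\|_{W^{1,4/3}}+\|B\|_{L^2}\|\phi\|_{L^4}\big)\le C\|\phi\|_{W^{1,4/3}},
\end{equation}
we obtain \eqref{eq:slope}.

{\it Step 2: Mean values.} We claim that $|\bar\sigma|+|\bar p|\le C(1+D)$. Otherwise there are $M_j\in\cS$ such that $k_j:=|(\bar\sigma_j,\bar p_j)|$ satisfies $(1+D_j)/k_j\to0$ and $(\bar\sigma_j,\bar p_j)/k_j\to(\xi_1,\xi_2)\ne0$. We may assume that the positively oriented parametrizations $f_j$ converge, uniformly and in $W^{1,2}$, to a bi-Lipschitz conformal map $f$. For fixed $\eta\in C^\infty(\Sp;\RR^3)$, the first variations $\delta E(\eta\circ f_j^{-1})$ are bounded, by \eqref{eq:var1} and the identity $\Delta=e^{-2w_j}\Delta_{\Sp}$. We divide \eqref{eq:force}, written with $\bar\sigma_j$, by $k_j$ and pass to the limit. In conformal charts this gives
$$-\xi_1\Delta f=\xi_2\,\partial_1f\times\partial_2f .$$
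As $f$ is nondegenerate, $\xi_1\ne0$. So $f$ is a smooth embedding with constant mean curvature, and its image is a round sphere. Area and volume pass to the limit, which contradicts the last condition in the definition of $\cS$.

The claim and Step 1 bound $\|p\|_{L^2}$, $\|\sigma\|_{L^4}$, and $\|G\|_{W^{-1,4}}$ by $C(1+D)$. Proposition \ref{prop:curv} completes the proof of \eqref{eq:all}.
\end{proof}

\section{Global evolution}\label{sec:5}

We can now state the main result.

\begin{theorem}[Global regularity and convergence]\label{thm:main}
Let $\beta,\mu^\pm>0$ and $H_0\in\RR$. Let $M(t)$, $t\in[0,T_*)$, be the maximal smooth solution starting from a surface $M^0$ of spherical type. Assume that $M^0$ satisfies \eqref{eq:threshold}, or that
\begin{equation}\label{eq:limsup}
\limsup_{t\to T_*}\Will(M(t))<8\pi .
\end{equation}
Then $T_*=\infty$ and $\int_0^\infty D\,{\rm d}t<\infty$. As $t\to\infty$, the surfaces $M(t)$ converge smoothly to an embedded equilibrium with the area and the volume of $M^0$.
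\end{theorem}

No rigid motions are needed for the convergence. By uniqueness, every symmetry of $M^0$ is inherited by $M(t)$ and by the limit. The theorem is proved in Subsection \ref{ssec:proof}, on the basis of the estimate of Subsection \ref{ssec:diss}.

\subsection{Dissipation bound}\label{ssec:diss}

\begin{prop}[Dissipation bound]\label{prop:diss}
A smooth solution with values in $\cS$ on $[t_0,t_1)$ satisfies \eqref{eq:key} and
\begin{equation}\label{eq:Dbound}
D^2(t)\le C\Big(1+\frac1{t-t_0}\Big)\qquad\forall\, t\in(t_0,t_1).
\end{equation}
\end{prop}

\begin{proof}
Fix a time, let $M$ be the surface at that time, and let $X_t$ be the flow of $u$ which starts there from the identity. It preserves volume and transports the two phases. Set $F:=\nabla X_t$ and $U:=u\circ X_t$. Testing \eqref{eq:weak} at time $t$ with $\varphi\circ X_t^{-1}$ gives
$$\int_{\RR^3}\Big(2\mu\sym(\nabla UF^{-1}):\sym(\nabla\varphi F^{-1})-(p\circ X_t)\tr(\nabla\varphi F^{-1})\Big)+\mathcal L_t'(X_t|_M)\varphi=0 .$$
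Here $\mathcal L_t(f):=E(f(M))+\int_M(\sigma\circ X_t)J_f$ for embeddings $f$ of $M$ with Jacobian $J_f$.

We differentiate at the fixed time, where $F=I$ and $\dot F=\nabla u$, and then take $\varphi=u$. The terms containing time derivatives of pressure and tension vanish because $u$ is admissible. With $v:=u|_M$, we get
$$a(\dot U,u)-\int_{\RR^3}(4\mu e(u)-pI):(\nabla u)^2+Q_\sigma(v)=0 .$$
On the other hand, $\frac12\frac{\rm d}{{\rm d}t}D^2=a(\dot U,u)-\int_{\RR^3}2\mu e(u):(\nabla u)^2$. Hence
$$\frac12\frac{\rm d}{{\rm d}t}D^2=\int_{\RR^3}S:(\nabla u)^2-Q_\sigma(v).$$

Note that $\||B|^2\|_{L^4}\le\|B\|_{L^\infty}^{3/2}\|B\|_{L^2}^{1/2}$. By \eqref{eq:var2}, \eqref{eq:all}, and H\"older's inequality,
$$\frac12\frac{\rm d}{{\rm d}t}D^2+c\|\nabla q\|_{L^2(M)}^2\le C(1+D)\Big(\|\nabla u\|_{L^4(\RR^3)}^2+\|\nabla v\|_{L^{8/3}(M)}^2\Big).$$
We apply Lemma \ref{lem:vel} below with $\rho=\varepsilon(1+D)^{-2/3}$. This is allowed for small $\varepsilon$, by \eqref{eq:all}. The right-hand side is then at most
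$$C\varepsilon^{3/2}\|\nabla q\|^2_{L^2(M)}+C\varepsilon^{-3/2}(1+D)^2D^2 .$$
Fixing $\varepsilon$ small proves \eqref{eq:key}.

The energy is nonnegative and bounded on $\cS$, so $\int_{t_0}^{t_1}D^2\le C$ by \eqref{eq:energy}. Thus \eqref{eq:key} gives $1+D^2(t)\le C(1+D^2(s))$ for $t_0<s<t$. Averaging over $s$ yields \eqref{eq:Dbound}.
\end{proof}

It remains to prove the lemma used above. The second variation controls only $q$, which is the normal part of $\nabla v$. The tangential part has to be recovered from the fluid equations.

\begin{lemma}[Velocity gradients]\label{lem:vel}
There is $c_0>0$ with the following property. Let $M\in\cS$, let $u$ be the admissible solution of \eqref{eq:weak}, and put $v=u|_M$ and $q_i=\nu\cdot\partial_iv$. If $0<\rho\le c_0/(1+\|B\|_{L^\infty})$, then
$$\|\nabla v\|_{L^{8/3}(M)}+\|\nabla u\|_{L^4(\RR^3)}\le C\Big(\rho^{3/4}\|\nabla q\|_{L^2(M)}+\rho^{-3/4}\|\nabla u\|_{L^2(\RR^3)}\Big).$$
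\end{lemma}

\begin{proof}
We use \eqref{eq:weak} only for fields tangent to $M$, for which $\delta E$ vanishes. Hence we may rescale to $\rho=1$. By Lemma \ref{lem:bilip}, for each $x\in M$ the set $M\cap B_{10}(x)$ is a graph over the tangent plane, with $C^2$ norm at most $\varepsilon_0:=Cc_0$. For small $c_0$, the signed distance $d$ from $M$ is smooth on $\{|d|<4\}$, and $n:=\nabla d$ satisfies $|\nabla n|\le1$ there.

{\it Step 1: The normal vorticity.} Consider the vector fields $T_j:=(n\times\nabla)_j$, $j=1,2,3$. They are tangent to $M$, and they are divergence free since $\curl n=0$. So they can be integrated by parts against the weight $\mu$ without boundary terms. With summation over repeated indices,
$$T_j\partial_j=0,\qquad\omega:=T_ju_j=n\cdot\curl u .$$
The commutators $[\partial_i,T_j]$ are first order operators with bounded coefficients.

Let $\psi$ be continuous, smooth up to $M$ from both sides, and supported in $\{|d|<4\}$. The field $\varphi_j:=T_j\psi$ is continuous across $M$, divergence free, and tangent to $M$. Moreover, $\dv_M\varphi=\dv_M(\nu\times\nabla\psi)=0$. So \eqref{eq:weak} reduces to
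$$\int\mu(\partial_iu_j+\partial_ju_i)\,\partial_iT_j\psi=0 .$$
We commute $\partial_i$ with $T_j$ and move $T_j$ onto the first factor. Since $T_j\partial_ju_i=0$ and $T_j\partial_iu_j=\partial_i\omega+O(|\nabla u|)$, we get
$$\Big|\int\mu\nabla\omega\cdot\nabla\psi\Big|\le C\int|\nabla u||\nabla\psi| .$$
The function $\omega$ is continuous across $M$, as it involves only tangential derivatives of $u$. We may therefore take $\psi=\chi(d)^2\omega$, with a fixed cut-off $\chi$ equal to one near zero. Since $|\omega|\le C|\nabla u|$, this gives $\|\chi(d)\omega\|_{H^1}\le C\|\nabla u\|_{L^2}$. The trace inequality on unit balls then yields
\begin{equation}\label{eq:omega}
\|\omega\|_{L^{8/3}(M)}\le C\|\nabla u\|_{L^2(\RR^3)} .
\end{equation}

{\it Step 2: The gradient on the membrane.} Fix $x\in M$, write $M_k:=M\cap B_k(x)$, and let $\bar u$ be the mean of $u$ on $B_5(x)$. By the trace and Poincar\'e inequalities,
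\begin{equation}\label{eq:trace}
\|v-\bar u\|_{L^4(M_4)}\le C\|\nabla u\|_{L^2(B_5(x))}.
\end{equation}
Recall that $\dv_Mv=0$. In graph coordinates we have, up to errors bounded by $C\varepsilon_0|\nabla v|$,
$$\partial_1v_1+\partial_2v_2=0,\qquad\partial_1v_2-\partial_2v_1=\omega,\qquad\partial_iv_3=q_i .$$
The interior estimate for the planar div-curl system gives
$$\|\nabla v\|_{L^{8/3}(M_1)}\le C\big\|\,|\omega|+|q|+|v-\bar u|+\varepsilon_0|\nabla v|\,\big\|_{L^{8/3}(M_2)} .$$
After an integration by parts, the average of $q_i=\nu\cdot\partial_i(v-\bar u)$ against a fixed bump function is bounded by \eqref{eq:trace}. Coordinate and covariant derivatives of $q$ differ by $O(\varepsilon_0|\nabla v|)$. Hence the Sobolev-Poincar\'e inequality for $q$ leads to
$$\|\nabla v\|_{L^{8/3}(M_1)}\le C\Big(\|\omega\|_{L^{8/3}(M_2)}+\|\nabla q\|_{L^2(M_3)}+\|\nabla u\|_{L^2(B_5(x))}+\varepsilon_0\|\nabla v\|_{L^{8/3}(M_3)}\Big).$$
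We raise this to the power $8/3$ and sum over a cover of $M$ with bounded overlap. For small $c_0$ the last term is absorbed. Using $\ell^2\subset\ell^{8/3}$ and \eqref{eq:omega}, we obtain the asserted bound on $\nabla v$.

{\it Step 3: The gradient in the fluid.} In each of $\Omega^\pm$, the field $u-\bar u$ solves the Stokes system with boundary values $v-\bar u$. We use the local $W^{1,4}$ estimate at a $C^2$ boundary \cite[Sec.~IV.5]{Gal}. Its lower order terms are controlled by the $L^2$ norm of $\nabla u$, once a constant is subtracted from the pressure. Since $W^{1,8/3}\subset W^{3/4,4}$ in two dimensions, \eqref{eq:trace} gives
$$\|\nabla u\|_{L^4(B_2(x))}\le C\big(\|\nabla v\|_{L^{8/3}(M_4)}+\|\nabla u\|_{L^2(B_5(x))}\big).$$
At distance at least one from $M$ we use the interior estimate instead. Summing the fourth powers over a cover of $\RR^3$ with bounded overlap concludes the proof.
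\end{proof}

\subsection{Global existence and convergence}\label{ssec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $M^0$ is an equilibrium, the solution is constant. Otherwise $M^0$ is not round and $D(0)>0$. By \eqref{eq:energy}, the quantity $\|H-H_0\|_{L^2}$ is then nonincreasing and drops at once. As $2\sqrt{\Will}\le\|H-H_0\|_{L^2}+|H_0|\sqrt{m_0}$, condition \eqref{eq:threshold} implies \eqref{eq:limsup}. In both cases, $M(t)\in\cS$ on $[t_0,T_*)$ for some $\delta$ and $t_0$. By Proposition \ref{prop:diss}, $D$ is bounded on this interval.

{\it Step 1: Global existence.} By \eqref{eq:all}, $\|B\|_{L^\infty}$ and $\|\nabla H\|_{L^4}$ stay bounded. Together with Lemma \ref{lem:bilip}, this shows that the surfaces $M(t)$ are single graphs in balls of a fixed radius, with uniform $W^{3,4}$ bounds. Up to translations, every sequence of them has a subsequence converging in $C^2$ to an embedded $W^{3,4}$ surface $M_*$. This surface is not round, because area and volume are preserved. The corresponding height functions are bounded in $W^{3,4}$, and hence converge in $X$.

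By this compactness and Proposition \ref{prop:local}, the existence time from $M(t)$ is bounded below independently of $t$. Thus $T_*=\infty$. The continuity statement of Proposition \ref{prop:local} shows in addition that $\{M(t):t\ge t_0+1\}$ is relatively compact in $C^\infty$, up to translations.

{\it Step 2: Convergence.} We have $D^2\in L^1(0,\infty)$ and, by \eqref{eq:key}, $\frac{\rm d}{{\rm d}t}D^2\le CD^2$. Hence $D(t)\to0$. Choose $t_j\to\infty$ and $x_j\in\RR^3$ such that $M(t_j)-x_j$ converges smoothly to some $M_\infty$. By \eqref{eq:slope} and \eqref{eq:all}, $M_\infty$ is an equilibrium, say with constants $(\sigma_\infty,p_\infty)$. The energy decreases to $E_\infty:=E(M_\infty)$.

For normal graphs over $M_\infty$, consider
$$\Lambda(h,\lambda_1,\lambda_2):=E(M_h)+\lambda_1\big(\Haus(M_h)-m_0\big)-\lambda_2\big(\vol(M_h)-\vol(M^0)\big).$$
It has the critical point $(0,\sigma_\infty,p_\infty)$. Near this point, $\Lambda$ is analytic on $H^4\times\RR^2$, and so is its gradient, with values in $L^2\times\RR^2$. The Hessian is elliptic of order four in $h$ and is Fredholm of index zero. Under these conditions the {\L}ojasiewicz-Simon inequality $|\Lambda-E_\infty|^{1-\theta}\le C\|\nabla\Lambda\|_{L^2\times\RR^2}$ holds near the critical point, for some $\theta\in(0,1/2]$ \cite{FM}.

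Suppose that $t$ is large and $M(t)-x_j=M_{h(t)}$ with $h(t)$ small in $H^4$. Then $(\bar\sigma,\bar p)$ is close to $(\sigma_\infty,p_\infty)$, by \eqref{eq:slope} and because $H$ is not constant on $M_\infty$. We interpolate \eqref{eq:slope} with the smooth bounds of Step 1. For every $\varepsilon\in(0,1)$ we get
$$(E-E_\infty)^{1-\theta}\le C\|G-\bar\sigma H-\bar p\|_{L^2}\le C_\varepsilon D^{1-\varepsilon}.$$
Hence $(E-E_\infty)^{1-\theta/2}\le CD$. If $E=E_\infty$ at some time, the solution is constant from then on. Otherwise, \eqref{eq:energy} and Lemma \ref{lem:ext} (i) give
$$-\frac{\rm d}{{\rm d}t}(E-E_\infty)^{\theta/2}\ge cD\ge c'\|\partial_th\|_{L^2}.$$
As long as $h$ stays small in $H^4$, we therefore have
$$\|h(t)\|_{L^2}\le\|h(t_j)\|_{L^2}+C\big(E(M(t_j))-E_\infty\big)^{\theta/2}.$$
The right-hand side tends to zero as $j\to\infty$. By interpolation with the smooth bounds, for one large $j$ the function $h(t)$ stays small in $H^4$ for all $t\ge t_j$. Thus $\int_0^\infty D<\infty$, and $h(t)$ converges in $L^2$ and hence smoothly. The limit is an equilibrium because $D\to0$.
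\end{proof}

\subsection{Initial data of finite energy}

The bound \eqref{eq:Dbound} does not depend on the initial dissipation. This allows us to start from surfaces whose curvature is merely square integrable. The initial value is attained in the Wasserstein distance $\overline W_2$ between area measures, which is the spatial distance considered in \cite{BKS}.

\begin{corollary}[Instantaneous smoothing]\label{cor:rough}
Let $M^0$ be the image of a bi-Lipschitz map $f^0\in W^{2,2}(\Sp;\RR^3)$, and assume that \eqref{eq:threshold} holds with strict inequality. Then there is a smooth solution on $(0,\infty)$ such that
$$\overline W_2(M(t),M^0)\le C\sqrt t,\qquad E(M(t))\le E(M^0),\qquad\|B\|_{L^\infty(M(t))}\le C\big(1+t^{-1/3}\big).$$
It converges smoothly to an equilibrium as $t\to\infty$.
\end{corollary}

\begin{proof}
We may assume that $M^0$ is not round. Since $\nabla f^0\in W^{1,2}$ has vanishing mean oscillation, the mollifications of $f^0$ are uniformly nondegenerate immersions, by the argument of \cite{SU}. Their areas, volumes, and energies converge to those of $f^0$. By \cite{LY} they are eventually embeddings. After rescaling to area $m_0$, they satisfy \eqref{eq:threshold} with a uniform margin. Hence the corresponding global solutions $M_j(t)$ stay in one class $\cS$.

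By \eqref{eq:Dbound} and \eqref{eq:all}, $D_j^2\le C(1+1/t)$ and the asserted curvature bound holds for $M_j(t)$. As $\dv_Mu=0$, the flow of $u$ transports the area measure. Thus
$$\overline W_2(M_j(t),M_j(0))\le\int_0^t\|u_j\|_{L^2(M_j)}\le C\int_0^tD_j\le C\sqrt t .$$
By the compactness in Step 1 of the proof of Theorem \ref{thm:main} and a diagonal argument, a subsequence converges smoothly on compact subintervals of $(0,\infty)$. The limit is a smooth solution in $\cS$ which satisfies the three bounds. Theorem \ref{thm:main} gives its convergence.
\end{proof}

We do not know whether the solution of Corollary \ref{cor:rough} is unique, nor whether $8\pi$ is optimal in \eqref{eq:limsup}. Membrane viscosity changes the scaling of the dissipation and is not covered by our argument.

\end{document}
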